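# On the failure of soliton resolution for the sine-Gordon and the cubic Klein–Gordon equations in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the sine-Gordon equation and the focusing cubic Klein–Gordon equation on $\mathbb R^2$ we construct smooth compactly supported data whose solutions are global forward in time, bounded in the energy space and uniformly convergent to $0$, but do not scatter. This disproves the soliton resolution conjecture for both equations.

## 1. Introduction

Our purpose is to decide whether soliton resolution holds for the real solutions of
$$u_{tt}-\Delta u+u=f(u),\qquad x\in\mathbb R^2, \tag{1.1}$$
when $f$ is cubic and focusing at the origin. The main examples are the sine-Gordon equation, $f(u)=u-\sin u$, and the cubic equation, $f(u)=u^3$.

The soliton resolution conjecture, see [So, Ta, NS], predicts that a global solution which is bounded in $H^1\times L^2$ splits, as $t\to\infty$, into a free wave and finitely many travelling waves. A weaker form allows translates of the elements of any compact set in place of the travelling waves. We show that both forms are false for (1.1), even along sequences of times.

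Let $Q$ be the ground state of the cubic nonlinear Schrödinger equation (NLS) in the plane. Theorem 5.3 gives solutions which, for all large $t$, stay as close as we wish in the energy norm to
$$\frac{\kappa}{\lambda(t)}\,Q\Big(\frac{x}{\lambda(t)}\Big)\cos\theta(t),\qquad \frac12\sqrt{\frac t{\log t}}\le\lambda(t)\le\sqrt t,\qquad \kappa^2=\frac{8}{f'''(0)}. \tag{1.2}$$
This lump spreads, so it is neither a soliton nor a breather. It spreads too slowly to be radiation.

We recall the closest results. For the cubic equation, [KSV] proves that global solutions with energy below that of the static ground state scatter. It also shows that the mass critical NLS governs the equation at large scales. Resolution is known for radial solutions of damped Klein–Gordon equations [BRS] and of the three dimensional energy critical wave equation [DKM]. For the latter there are spreading bubbles [DK], but they are rescaled static solutions, whereas (1.1) has no scaling symmetry. The weak form of the conjecture is proved in [Ta] for the mass supercritical, energy subcritical NLS in dimension at least 5.

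Long lived lumps of the planar sine-Gordon equation have been observed numerically [PZ], and formal arguments suggest that they never disperse [Fo]. Rigorous work on small oscillating states, such as [GGSZ, KM], concerns time periodic solutions on the line. To our knowledge, no finite energy solution of the planar sine-Gordon equation was known not to scatter.

For the NLS itself, solutions like (1.2) follow from the log-log blow up solutions of [MR1, MR2, MR3] by the pseudo-conformal symmetry. Equation (1.1) has neither this symmetry nor a conserved mass. Theorems on the nonrelativistic limit, such as [MN], compare it with the NLS on bounded intervals of the slow time. We need a comparison all the way to a singularity of the NLS.

Two steps of our proof resemble those of Cuccagna [Cu], see also [Ba]. One step is a Birkhoff normal form, which produces an effective Hamiltonian. The other is a choice of coordinates near a solitary wave, adapted to an Abelian group with unbounded generators, in which a coordinate is the momentum of the solution minus the momentum of the remainder. Here the normal form comes first, because the phase invariance appears only after it. The group is generated by the phase and by the dilations. We do not need exact Darboux coordinates.

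Several tools are borrowed. Hyperbolic coordinates and normal forms for Klein–Gordon equations go back to [Kl] and [Sh]. The monotonicity formula in Sect. 4 is that of Merle and Raphaël [MR1], which we reprove with an error term. Its tolerance of a slowly growing energy was exploited in [PR, CR]. The shooting argument is of a familiar type, see [CMM].

A few comments on the proof. In hyperbolic coordinates, $t=\infty$ becomes a finite time for an approximate NLS, and (1.2) becomes a blow up at exactly that time. The main difficulty is to show that the effective Hamiltonian grows more slowly than the kinetic energy. Estimates at fixed time just fail to give this, because of the relativistic frequencies. In Sect. 3 we regularize the normal form and gain the missing power from a local smoothing estimate. In Sect. 5 we adjust one parameter in the data so that the blow up occurs at the right time.

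Besides classical facts, we use one published result, the spectral property stated in Theorem 2.2. Its proof in dimension 2, in [FMR], is numerically assisted. We do not treat quadratic terms in $f$. Since our solutions are selected by shooting, we make no claim about generic data.

## 2. Set up

- On $\mathbb R^2$ and on the hyperbolic plane $\mathbb H^2$ we write $\langle g,h\rangle=\operatorname{Re}\int g\bar h$. The $L^p$ norm is $\|\cdot\|_p$, and $\|\cdot\|=\|\cdot\|_2$. Until Corollary 5.4 all functions are radial.
- $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ in $\mathbb R^2$. It is unique [Kw]. It is $O(e^{-|y|})$, and so are its derivatives.
- We set $E(v)=\frac12\|\nabla v\|^2-\frac14\|v\|_4^4$ on $\mathbb R^2$, with gradient $E'(v)=-\Delta v-|v|^2v$. We have $E(Q)=0$. The same functional on $\mathbb H^2$ is denoted by $E_{\mathbb H}$.
- $\Lambda=1+y\cdot\nabla$ is the antisymmetric generator of the dilations.
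- The energy of (1.1) is $\mathcal E(u)=\int\frac12(u_t^2+|\nabla u|^2+u^2)-P(u)\,dx$, where $P'=f$ and $P(0)=0$.

Our hypotheses are the following.

**(A1)** $f\in C^\infty(\mathbb R,\mathbb R)$ and $f(0)=f'(0)=f''(0)=0$.

**(A2)** $f'''(0)>0$.

Dividing $u$ by the constant $\kappa$ in (1.2), we may assume in the proofs that $f(u)=\frac43u^3+O(u^4)$. Then $\kappa=1$.

### 2.1 The ground state

For radial $v\in H^1(\mathbb R^2,\mathbb C)$ set
$$d(v)=\inf_{\mu>0,\ \gamma\in\mathbb R}\|e^{-i\gamma}\mu\, v(\mu\,\cdot)-Q\|_{H^1}.$$

**Lemma 2.1.** *For every $\eta>0$ there is $\alpha>0$ with the following property. If $v\ne0$, $\|v\|^2\le\|Q\|^2+\alpha$ and $E(v)\le\alpha\|\nabla v\|^2$, then $d(v)<\eta$.*

*Proof.* Let $v_n$ satisfy the hypotheses with $\alpha_n\to0$. Rescale so that $\|\nabla v_n\|=\|\nabla Q\|$. Radial $H^1$ embeds compactly in $L^4$, so a subsequence converges weakly to a function $v$ with
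$$\|v\|_4^4\ge2\|\nabla Q\|^2,\qquad \|v\|\le\|Q\|,\qquad \|\nabla v\|\le\|\nabla Q\|.$$
By [We, Kw] we have $\|v\|_4^4\le2\|Q\|^{-2}\|v\|^2\|\nabla v\|^2$, with equality only for multiples of dilations of $Q$. Hence $v=e^{i\gamma}Q$ and the convergence is strong. ∎

For $R=R_1+iR_2$ set
$$\mathcal D(R)=\int|\nabla R|^2+e^{-|y|}|R|^2,\qquad H(R)=\int|\nabla R|^2+(Q\,y\cdot\nabla Q)(3R_1^2+R_2^2).$$
The following is the radial case of the spectral property formulated in [MR1].

**Theorem 2.2** ([FMR]). *There is $c>0$ such that $H(R)\ge c\,\mathcal D(R)$ for every radial $R\in H^1(\mathbb R^2,\mathbb C)$ which is orthogonal, for $\langle\ ,\ \rangle$, to $Q$, $\Lambda Q$, $i\Lambda Q$ and $i\Lambda^2Q$.*

The form $H$ is bounded with respect to $\mathcal D$. Subtracting from $R$ its projection on these four functions, we get, for all radial $R$ and with a new $c>0$,
$$H(R)\ge c\,\mathcal D(R)-C\big(\langle R,Q\rangle^2+\langle R,\Lambda Q\rangle^2+\langle R,i\Lambda Q\rangle^2+\langle R,i\Lambda^2Q\rangle^2\big). \tag{2.1}$$

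### 2.2 Hyperbolic coordinates

In the cone $t>|x|$ write $t=\rho\cosh r$ and $|x|=\rho\sinh r$, so that $r$ is the geodesic radius on $\mathbb H^2$. We use the commuting selfadjoint operators
$$D=\sqrt{-\Delta_{\mathbb H}},\qquad k=D/\rho,\qquad\omega=\sqrt{1+k^2}.$$
For $w=\rho u$, equation (1.1) becomes
$$w_{\rho\rho}+\omega^2w=F,\qquad F:=\rho f(w/\rho). \tag{2.2}$$
This is a semilinear wave equation with propagation speed $1/\rho$. Data in $C_c^\infty(\mathbb H^2)$ at $\rho=\rho_0$ give a smooth solution with compact spatial support. It depends continuously on the data, and it can be continued as long as $w$ stays bounded. The number $\rho_0$ will always be large.

Set $z=w+i\omega^{-1}w_\rho$. Since $\partial_\rho\omega=-k^2/(\rho\omega)$, we have
$$z_\rho=-i\omega z+G,\qquad G:=i\omega^{-1}F+i\rho^{-1}k^2\omega^{-2}\operatorname{Im}z. \tag{2.3}$$
We measure functions on $\mathbb H^2$ with the $\rho$ dependent norm
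$$\|g\|_X=\|g\|+\rho^{-1/2}\|\omega^{1/2}Dg\|.$$
In particular $\|\nabla g\|\le\rho^{1/2}\|g\|_X$ and $\|kg\|\le\rho^{-1/2}\|g\|_X$.

**Lemma 2.3.** *For radial $g$ and $\rho\ge2$,*
$$\|g\|_\infty\le C(\rho\log\rho)^{1/2}\|g\|_X,\qquad |g(r)|^2\le \frac{C\rho^{1/2}}{\sinh r}\|g\|_X^2,\qquad\|\nabla g\|_4\le C\rho\|g\|_X. \tag{2.4}$$

*Proof.* The heat kernel of $\mathbb H^2$ at time $t$ is bounded by $C/t$. So the spectral projection on $\{D\le n\}$ maps $L^2$ to $L^\infty$ with norm at most $Cn$. Let $g_n$, $n=1,2,4,\dots$, be the dyadic spectral pieces of $g$. Then $\|g\|_\infty\le C\sum n\|g_n\|$. By the Cauchy–Schwarz inequality, the terms with $n\le\rho$ contribute at most $C(\log\rho)^{1/2}\|g\|_{H^1}$, and the others at most $C\|\omega^{1/2}Dg\|$.

The second bound follows from $|g(r)|^2\le2\int_r^\infty|g||g_r|\,dr'$. The third follows from $D^{3/2}\le\rho^{1/2}\omega^{1/2}D$ and the Sobolev embedding $H^{3/2}(\mathbb H^2)\subset W^{1,4}(\mathbb H^2)$, see [Tr, Ch. 7]. ∎

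### 2.3 A priori bounds

Until the end of Sect. 3 we consider a solution of (2.2) as above, on an interval $I=[\rho_0,\rho_1]$, and we assume the following.

**(B)** On $I$ we have $\|z\|\le2\|Q\|$ and $\|\omega^{1/2}Dz\|^2\le\rho\log^2\rho$.

**Definition 2.4.** We write $A\lessapprox A'$ if $|A|\le C(\log\rho)^CA'$ on $I$, with $C$ depending only on $f$. We denote by $\mathcal O(A')$ any function whose $L^2$ norm is $\lessapprox A'$.

By (B) and (2.4), $\|z\|_X\lessapprox1$ and $\|z\|_\infty+\|\nabla z\|\lessapprox\rho^{1/2}$. Since $w=\operatorname{Re}z$, we can write
$$F=\frac1{2\rho^2}\big(|z|^2z+N(z)\big)+F_1,\qquad N(z):=\tfrac13z^3+|z|^2\bar z+\tfrac13\bar z^3, \tag{2.5}$$
where $|F_1|\le C\rho^{-3}|w|^4$ and $|\nabla F_1|\le C\rho^{-3}|w|^3|\nabla w|$.

**Lemma 2.5.** *We have*
$$\|F\|+\rho^{-1/2}\|\nabla F\|\lessapprox\rho^{-1},\qquad\|F_1\|+\rho^{-1/2}\|\nabla F_1\|\lessapprox\rho^{-3/2}, \tag{2.6}$$
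$$\|G\|_X\lessapprox\rho^{-1},\qquad G=iF+\mathcal O(\rho^{-3/2}),\qquad z_\rho=-iz+\mathcal O(\rho^{-1/2}), \tag{2.7}$$
$$\big|\,\|z(\rho)\|^2-\|z(\rho_0)\|^2\big|\le\rho_0^{-1/2}. \tag{2.8}$$

*Proof.* For (2.6), place all factors but one in $L^\infty$. Then (2.7) follows from (2.3), because $1-\omega^{-1}$, $k^2\omega^{-2}$ and $\omega-1$ are all at most $k$.

For (2.8) consider
$$A=\tfrac12\|w_\rho\|^2+\tfrac12\|\omega w\|^2-\rho^2\int P(w/\rho).$$
The quadratic part equals $\frac12\|z\|^2+\frac12\|kz\|^2$, and $\|w\|_4^4\lessapprox\rho$. So $A-\frac12\|z\|^2\lessapprox\rho^{-1}$. By (2.2),
$$A_\rho=-\rho^{-3}\|\nabla w\|^2+\int\big(wf(w/\rho)-2\rho P(w/\rho)\big)\lessapprox\rho^{-2}.$$
Integration gives (2.8) for large $\rho_0$. ∎

## 3. Birkhoff normal form

### 3.1 The homological equation

The polynomial $N$ is nonresonant for the flow $z\mapsto e^{-i\theta}z$. Indeed
$$B(z)=\tfrac1{12}z^3-\tfrac14|z|^2\bar z-\tfrac1{24}\bar z^3$$
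solves
$$dB(z)(-iz)+iB(z)+\tfrac i2N(z)=0. \tag{3.1}$$
Set $\tilde z=z+\rho^{-2}B(z)$. Then
$$\|\tilde z-z\|+\rho^{-1/2}\|\nabla(\tilde z-z)\|\lessapprox\rho^{-1}. \tag{3.2}$$

The map $Ug=(\sinh r/r)^{1/2}g$ is unitary from radial $L^2(\mathbb H^2)$ to radial $L^2(\mathbb R^2)$. It satisfies
$$U\Delta_{\mathbb H}U^{-1}=\Delta-q,\qquad q(r)=\tfrac14\big(1+r^{-2}-\sinh^{-2}r\big),$$
and $q$ is positive and bounded. Our new variables are
$$v=e^{i\rho}U\tilde z,\qquad\tau=-\frac1{2\rho}. \tag{3.3}$$

**Lemma 3.1.** *We have*
$$v_\tau=-iE'(v)+\mathcal O(\rho^{1/2})+\Delta\,\mathcal O(\rho^{-1/2}). \tag{3.4}$$

*Proof.* We have
$$\omega=1+\tfrac12k^2-\tfrac12k^2m_1,\qquad m_1:=\frac{\omega-1}{\omega+1}, \tag{3.5}$$
and $m_1z=\mathcal O(\rho^{-1/2})$. By (2.7),
$$\partial_\rho\big(\rho^{-2}B(z)\big)=\rho^{-2}dB(z)(-iz)+\mathcal O(\rho^{-3/2}).$$
Add this to (2.3) and use (2.5)–(2.7), (3.1) and (3.2). We obtain
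$$2\rho^2(\tilde z_\rho+i\tilde z)=i\big(\Delta_{\mathbb H}\tilde z+|\tilde z|^2\tilde z\big)+\mathcal O(\rho^{1/2})+\Delta_{\mathbb H}\mathcal O(\rho^{-1/2}).$$
Now apply $e^{i\rho}U$ and note that $\partial_\tau=2\rho^2\partial_\rho$. The terms containing $q$ are $\mathcal O(1)$. The cubic term becomes $i\frac r{\sinh r}|v|^2v$. It differs from $i|v|^2v$ by $\mathcal O(\rho^{1/2})$, because $1-\frac r{\sinh r}\le Cr$ and $r|v|^2\le C\|v\|\|\nabla v\|\lessapprox\rho^{1/2}$. ∎

### 3.2 Local smoothing

Let $m(k)$ be either $m_1$ or $m_2:=1-\omega^{-1}$. In both cases $|m|+|km'|\le C\min(1,k^2)$. Set $h=m(k)z$. By (2.3),
$$h_\rho=-i\omega h+G_h,\qquad G_h=mG-\rho^{-1}km'z.$$
Since $\omega(|m|+|km'|)\le Ck$, we have
$$\|h\|_X\lessapprox1,\qquad\|\omega h\|\lessapprox\rho^{-1/2},\qquad\|\omega G_h\|\lessapprox\rho^{-3/2}. \tag{3.6}$$

**Lemma 3.2.** *For $\sigma\in I$ let $J=I\cap[\sigma,2\sigma]$ and $a=\sigma^{-1/4}$. Then*
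$$\int_J\|\nabla h\|^2_{L^2(r\le2a)}\,d\rho\lessapprox\sigma^{7/4}. \tag{3.7}$$

*Proof.* Let $\varphi=r(a^2+r^2)^{-1/2}$, $V=\varphi\,\partial_r$ and $M=V+\frac12\operatorname{div}V$. The operator $M$ is antisymmetric. From $\operatorname{div}V=\varphi'+\varphi\coth r$ we get $|\operatorname{div}V|\le Ca^{-1}$ and $|\Delta_{\mathbb H}\operatorname{div}V|\le Ca^{-3}$. In particular $\|Mg\|\le C\rho\|\omega g\|$ on $J$. For radial $h$, integration by parts gives
$$\langle D^2h,Mh\rangle=\int\varphi'|\nabla h|^2-\tfrac14\int(\Delta_{\mathbb H}\operatorname{div}V)|h|^2.$$

Consider $Y=\langle i\omega h,Mh\rangle$. By (3.6), $Y\lessapprox1$. Since $\langle g,Mg\rangle=0$ for every $g$,
$$Y_\rho=\rho^{-2}\langle D^2h,Mh\rangle+\langle i(\partial_\rho\omega)h+i\omega G_h,Mh\rangle+\langle i\omega h,MG_h\rangle.$$
By (3.6) the last two terms are $\lessapprox\rho^{-1}$, and so is $\rho^{-2}a^{-3}\|h\|^2$. Hence $\int_J\int\varphi'|\nabla h|^2\lessapprox\sigma^2$. Finally $\varphi'>0$, and $\varphi'\ge c/a$ for $r\le2a$. ∎

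**Definition 3.3.** A function $T$ on $I$ is *negligible* if $\int_{\rho_0}^\rho T\lessapprox\rho^{15/16}$.

For instance, $T$ is negligible if $T\lessapprox\rho^{-1/16}$, or if $T$ is the derivative of a function which is $\lessapprox1$.

**Lemma 3.4.** *Let $g_1,\dots,g_5$ be radial, with $\|g_j\|_X\lessapprox1$. Then the following functions are negligible:*
$$T_1=\rho^{-2}\!\int|g_1g_2||\nabla g_3||\nabla h|,\quad T_2=\rho^{-2}\!\int|hg_1||\nabla g_2||\nabla g_3|,\quad T_3=\rho^{-2}\!\int|h||g_1\cdots g_5|.$$

*Proof.* By (2.4) and (3.6), $T_3\lessapprox\|h\|\lessapprox\rho^{-1/2}$.

For $T_1$ and $T_2$ we work on an interval $J$ as in Lemma 3.2. By the second bound in (2.4), the region $r\ge a$ contributes to each of them
$$\lessapprox\rho^{-2}\cdot\rho^{1/2}a^{-1}\cdot\rho\lessapprox\rho^{-1/4}.$$

Set $n=\rho^{-1/2}\|\nabla h\|_{L^2(r\le2a)}$. By (3.7) and Hölder's inequality,
$$\int_Jn\lessapprox\sigma^{7/8},\qquad\int_Jn^{1/2}\lessapprox\sigma^{15/16}.$$
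The region $r\le a$ contributes $\lessapprox n$ to $T_1$. By the first and third bounds in (2.4), it contributes $\lessapprox\rho^{1/2}\|h\|_{L^2(r\le a)}$ to $T_2$.

To estimate this norm write $h=D^2h_1$, where $h_1=\rho^{-2}k^{-2}m(k)z$ and $\|\nabla h_1\|\lessapprox\rho^{-3/2}$. Let $0\le\chi\le1$ be equal to $1$ for $r\le a$ and to $0$ for $r\ge2a$, with $|\nabla\chi|\le C/a$. Then
$$\rho\int\chi|h|^2=\rho\,\langle\nabla h_1,\nabla(\chi h)\rangle\lessapprox n+\rho^{-3/4}.$$
Therefore $\int_J(T_1+T_2)\lessapprox\sigma^{15/16}$. We conclude by summing over dyadic values of $\sigma$. ∎

### 3.3 The effective Hamiltonian

Set
$$K=\tfrac12\|\omega^{1/2}Dz\|^2-\tfrac14\|z\|_4^4.$$
Each of the two terms may be of order $\rho$. The next lemma shows that their difference varies much less.

**Lemma 3.5.** *We have $K(\rho)-K(\rho_0)\lessapprox\rho^{15/16}$. If $K(\rho_0)\le0$, then on $I$*
$$K\le C\rho^{15/16}\log^C\rho,\qquad E(v)\le C\rho^{15/16}\log^C\rho. \tag{3.8}$$

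*Proof.* We write $\equiv$ for equality modulo negligible functions. By (2.3),
$$\frac d{d\rho}\tfrac12\|\omega^{1/2}Dz\|^2=\langle D^2z,iF\rangle-\frac1{2\rho}\langle k^2\omega^{-1}Dz,D\bar z\rangle.$$
The last term is negligible. Indeed $S=\rho^{-1}\langle ik^2\omega^{-2}Dz,D\bar z\rangle$ satisfies $S\lessapprox1$ and, by (2.3) and (2.7),
$$S_\rho-2\rho^{-1}\langle k^2\omega^{-1}Dz,D\bar z\rangle\lessapprox\rho^{-1}.$$

Next, by (3.5),
$$-\frac d{d\rho}\tfrac14\|z\|_4^4=\frac1{2\rho^2}\langle|z|^2z,iD^2z\rangle-\frac1{2\rho^2}\langle\nabla(|z|^2z),i\nabla m_1z\rangle-\langle|z|^2z,G\rangle.$$
The middle term is negligible by Lemma 3.4. In the last term we may replace $G$ by $iF$, by (2.7) and $|z|^2z=\mathcal O(\rho)$.

We add the two identities and insert (2.5). The terms with $F_1$ are $\lessapprox\rho^{-1/2}$. The resonant terms cancel, because
$$\langle D^2z,i|z|^2z\rangle+\langle|z|^2z,iD^2z\rangle=0,\qquad\langle|z|^2z,i|z|^2z\rangle=0.$$
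We are left with
$$K_\rho\equiv\rho^{-2}\mathcal N(z),\qquad\mathcal N(z):=\tfrac12\langle E_{\mathbb H}'(z),iN(z)\rangle. \tag{3.9}$$

Let $\mathcal M(z)=\langle E_{\mathbb H}'(z),B(z)\rangle$. Since $E_{\mathbb H}'(e^{-i\theta}z)=e^{-i\theta}E_{\mathbb H}'(z)$, the homological equation (3.1) gives
$$d\mathcal M(z)(-iz)=-\mathcal N(z). \tag{3.10}$$
After one integration by parts, $\mathcal M$ and $\mathcal N$ are sums of real parts of terms $c\int g_1g_2\nabla g_3\cdot\nabla g_4$ and $c\int g_1\cdots g_6$, with each $g_j$ equal to $z$ or $\bar z$. By (2.4), such multilinear forms are $\lessapprox\rho^2\prod\|g_j\|_X$.

The function $z_\rho+iz$ is not controlled in $X$, so we evaluate $\mathcal M$ at the regularized variable $\zeta=\omega^{-1}z$. We have
$$z-\zeta=m_2z,\qquad\zeta_\rho=-i\zeta-im_2z+G_\zeta,\qquad G_\zeta=\omega^{-1}G+\rho^{-1}k^2\omega^{-3}z,$$
and $\|G_\zeta\|_X\lessapprox\rho^{-1}$. After multiplication by $\rho^{-2}$, every term containing a factor $m_2z$ is negligible by Lemma 3.4, and every term containing $G_\zeta$ is $\lessapprox\rho^{-1}$. Hence, by (3.9) and (3.10),
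$$K_\rho\equiv\rho^{-2}\mathcal N(\zeta)\equiv-\frac d{d\rho}\big(\rho^{-2}\mathcal M(\zeta)\big)\equiv0.$$
The last step uses $\rho^{-2}\mathcal M(\zeta)\lessapprox1$. This proves the statements on $K$.

Finally, $q\ge0$ and $\sinh r\ge r$ give $E(v)\le E_{\mathbb H}(\tilde z)$. By (3.2), $E_{\mathbb H}(\tilde z)-E_{\mathbb H}(z)\lessapprox1$. Also $E_{\mathbb H}(z)\le K$, since $\omega\ge1$. ∎

## 4. Coordinates near the ground state

### 4.1 Modulation

Set $\Phi=\Phi_b=e^{-ib|y|^2/4}Q$. A direct computation gives
$$E'(\Phi)+\Phi-ib\Lambda\Phi=-\Psi,\qquad\Psi:=\tfrac14b^2|y|^2\Phi,\qquad E(\Phi)=\tfrac18b^2\|yQ\|^2. \tag{4.1}$$

**Lemma 4.1** (Modulation). *For small $\eta>0$ there are smooth functions $\mu>0$, $\gamma\in\mathbb R/2\pi\mathbb Z$ and $b\in\mathbb R$ on $\{d(v)<3\eta\}$ such that*
$$v=\mu^{-1}e^{i\gamma}\psi(\cdot/\mu),\qquad\psi=\Phi_b+R,\qquad|b|+\|R\|_{H^1}\le C\eta, \tag{4.2}$$
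$$\langle R,\Lambda\Phi\rangle=\langle R,i\Lambda\Phi\rangle=\langle R,i\Lambda^2\Phi\rangle=0. \tag{4.3}$$
*The quantities $b$ and $R$ are invariant under phase rotations and dilations of $v$.*

*Proof.* The left hand sides of (4.3) are smooth in $(v,\mu,\gamma,b)$, since the dilation can be moved onto the test functions. At $v=Q$, their Jacobian in the parameters is, up to signs, the matrix of the products of $\Lambda Q$, $iQ$, $\frac i4|y|^2Q$ with $\Lambda Q$, $i\Lambda Q$, $i\Lambda^2Q$. It is invertible, because
$$\langle Q,\Lambda Q\rangle=0,\qquad\langle Q,\Lambda^2Q\rangle=-\|\Lambda Q\|^2,\qquad\langle|y|^2Q,\Lambda Q\rangle=-\|yQ\|^2.$$
The implicit function theorem gives the parameters near $Q$. By local uniqueness they extend along the orbits of the group. ∎

**Remark 4.2.** The momentum of the dilations is $\Pi(\psi)=\frac12\langle i\Lambda\psi,\psi\rangle$. For decaying $R$, (4.3) gives $\Pi(\psi)-\Pi(R)=\frac b4\|yQ\|^2$. So $b$ is a momentum coordinate of the kind used in [Cu, Sect. 2.3]. The unbounded terms generated by the group will drop out of its equation.

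### 4.2 The reduced inequalities

Let $v(\tau)$ be a $C^1$ curve in $\{d(v)<3\eta\}$, and define $s$ by $ds=\mu^{-2}d\tau$. Define the distribution $\mathcal R$ by
$$\psi_s=-iE'(\psi)-i\gamma_s\psi+\frac{\mu_s}\mu\Lambda\psi+\mathcal R. \tag{4.4}$$
Thus $\mathcal R=0$ if $v$ solves the NLS. We write $\mathcal D=\mathcal D(R)$ and set
$$\ell=\log\mu+\|yQ\|^{-2}\langle R,|y|^2\Phi\rangle.$$

**Lemma 4.3.** *Let $\eta$ be small. At any time at which $\|\mathcal R\|_{H^{-2}}\le\varepsilon$ and $E(\psi)\le\varepsilon$, we have, with absolute constants $c,C>0$,*
$$b_s\ge c\,\mathcal D-C(b^4+\varepsilon), \tag{4.5}$$
$$|\ell_s+b|\le C(\mathcal D+b^2+\varepsilon). \tag{4.6}$$

*Proof.* Since $\|R\|_4^2\le C\|R\|\|\nabla R\|$, we have
$$\int e^{-|y|/2}|R|^3+\int|R|^4\le C\eta\,\mathcal D. \tag{4.7}$$

We pair (4.4) with $i\Lambda\Phi$. By (4.3) and the antisymmetry of $\Lambda$, the terms with $\gamma_s$ and $\mu_s$ vanish. Also
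$$\langle\partial_b\Phi,i\Lambda\Phi\rangle=\tfrac14\|yQ\|^2,\qquad\langle R_s,i\Lambda\Phi\rangle=-b_s\langle R,i\Lambda\partial_b\Phi\rangle.$$
Hence
$$\big(\tfrac14\|yQ\|^2+O(\eta)\big)b_s=-\langle E'(\psi),\Lambda\Phi\rangle+O(\varepsilon). \tag{4.8}$$

Let
$$W(\Phi,R)=\tfrac14|\Phi+R|^4-\tfrac14|\Phi|^4-\operatorname{Re}(|\Phi|^2\Phi\bar R),$$
so that
$$E(\psi)=E(\Phi)+\langle E'(\Phi),R\rangle+\tfrac12\|\nabla R\|^2-\int W. \tag{4.9}$$
For a Schwartz function $R$, scaling gives
$$\langle E'(\psi),\Lambda\psi\rangle=2E(\psi),\qquad\int\partial_RW\cdot\Lambda R+\partial_\Phi W\cdot\Lambda\Phi=2\int W.$$
Since $E'(\psi)=E'(\Phi)-\Delta R-\partial_RW$, it follows that
$$-\langle E'(\psi),\Lambda\Phi\rangle=-2E(\psi)-\langle\Lambda E'(\Phi),R\rangle+\|\nabla R\|^2+\int(\partial_\Phi W\cdot\Lambda\Phi-2W).$$
This identity extends to all $R\in H^1$ by density.

By (4.1) and (4.3), the second term on the right equals $\langle\Lambda\Psi,R\rangle=O(b^2\mathcal D^{1/2})$. For $b=0$ the part of $W$ which is quadratic in $R$ is $\frac12Q^2(3R_1^2+R_2^2)$. Using (4.7), we get
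$$-\langle E'(\psi),\Lambda\Phi\rangle=-2E(\psi)+H(R)+O(\eta\mathcal D+b^2\mathcal D^{1/2}). \tag{4.10}$$

We now apply (2.1). By (4.3), its last three products are $O(|b|\mathcal D^{1/2})$. For the first one, (4.1), (4.3) and (4.9) give
$$\langle R,Q\rangle=-E(\psi)+O(b^2+\mathcal D).$$
For small $\eta$, the right hand side of (4.10) is therefore at least
$$c\,\mathcal D-Cb^4-2E(\psi)-CE(\psi)^2.$$
Since $|E(\psi)|\le C\eta$ and $E(\psi)\le\varepsilon$, the sum of the last two terms is at least $-3\varepsilon$. With (4.8) this proves (4.5).

For (4.6) set $n_1=\gamma_s-1$ and $n_2=\mu_s/\mu+b$. Let $\mathcal H=E''(\Phi)+1-ib\Lambda$, which is symmetric for $\langle\ ,\ \rangle$. Then (4.4) reads
$$R_s+b_s\partial_b\Phi+in_1\psi-n_2\Lambda\psi=-i\mathcal HR+i\Psi+O(Q|R|^2+|R|^3)+\mathcal R. \tag{4.11}$$
We pair it with the three functions in (4.3). By the invertibility of the matrix in Lemma 4.1,
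$$|b_s|+|n_1|+|n_2|\le C(\mathcal D^{1/2}+b^2+\varepsilon). \tag{4.12}$$

Next we pair (4.11) with $|y|^2\Phi$. This function is orthogonal to $\partial_b\Phi$, $i\Phi$ and $i\Psi$. Moreover
$$\langle\Lambda\Phi,|y|^2\Phi\rangle=-\|yQ\|^2,\qquad\mathcal H(i|y|^2\Phi)=-4i\Lambda\Phi+2b|y|^2\Phi-i|y|^2\Psi.$$
By (4.3), the term with $\mathcal HR$ thus contributes $O(|b|\mathcal D^{1/2})$. With (4.7) and (4.12) we obtain
$$\frac d{ds}\langle R,|y|^2\Phi\rangle+n_2\|yQ\|^2=O(\mathcal D+b^2+\varepsilon),$$
which is (4.6). ∎

By (4.5) and (4.6) there is an absolute constant $C_1$ such that $|\ell_s+b|\le C_1b_s+C(b^2+\varepsilon)$. Set $\ell^\pm=\ell\pm C_1b$, so that $\ell^\pm=\log\mu+O(\eta)$. If in addition $b>0$ and $\varepsilon\le b^4$, then for small $\eta$
$$\ell^+_s\ge-2b,\qquad\ell^-_s\le-\tfrac12b,\qquad b_s\ge-Cb^4. \tag{4.13}$$

## 5. The nonscattering solutions

### 5.1 Choice of the data

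We fix constants in the following order: $\delta>0$ small, then $\eta\ll\delta$, then $\alpha\le\delta$ as in Lemma 2.1.

Next we choose a radial $\psi_0\in C_c^\infty(\mathbb R^2,\mathbb C)$ such that
$$\|\psi_0-Q\|_{H^1}<\eta,\qquad\|\psi_0\|^2<\|Q\|^2+\alpha,\qquad E(\psi_0)<0,\qquad b(\psi_0)>0. \tag{5.1}$$
To see that this is possible, consider $(1+C_0\beta^2)\Phi_\beta$ with $C_0$ large and then $\beta>0$ small. By (4.1) its energy is
$$\big(\tfrac18\|yQ\|^2-C_0\|Q\|^2\big)\beta^2+O(\beta^4)<0,$$
and its parameter $b$ is $\beta+O(\beta^2)$. So it satisfies (5.1). These are open conditions in $H^1$, and we take a $C_c^\infty$ approximation.

Finally we take $\rho_0$ large. For
$$\frac1{3\log\rho_0}\le\rho_0\mu_0^2\le3\delta \tag{5.2}$$
we solve (2.2) with the data
$$(w+iw_\rho)|_{\rho=\rho_0}=e^{-i\rho_0}U^{-1}\big(\mu_0^{-1}\psi_0(\cdot/\mu_0)\big). \tag{5.3}$$
The right hand side $g$ of (5.3) satisfies $\|D^jg\|\le C_j\mu_0^{-j}$. Also $|\omega^{\pm1}-1|\le k^2$, and $\rho_0\mu_0\to\infty$ as $\rho_0\to\infty$. So (B) holds strictly at $\rho_0$. By (3.2), as $\rho_0\to\infty$ and uniformly in (5.2),
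$$\mu_0\,v|_{\rho=\rho_0}(\mu_0\,\cdot)\to\psi_0\ \text{ in }H^1,\qquad\mu_0^2K(\rho_0)\to E(\psi_0)<0. \tag{5.4}$$

Set
$$\Theta^+=2\ell^++\log(\rho/\delta),\qquad\Theta^-=2\ell^-+\log(\rho\log\rho).$$
Then $\Theta^->\Theta^+$ for large $\rho_0$. We say that the solution is *trapped* on $I=[\rho_0,\rho_1]$ if on $I$ it satisfies (B) and the following two conditions.

**(T1)** $d(v)\le2\eta$ and $b\ge1/\log\rho$.

**(T2)** $\Theta^+\le0\le\Theta^-$.

By (5.1) and (5.4), (T1) holds strictly at $\rho_0$. Condition (T2) implies
$$\frac1{2\log\rho}\le\rho\mu^2\le2\delta. \tag{5.5}$$

**Lemma 5.1.** *Let $\rho_0$ be large and let the solution be trapped on $I$. Then the inequalities in (B) and (T1) are strict on $I$, and*
$$\|z\|_X^2\le C\log\rho. \tag{5.6}$$
*Moreover $\Theta^+_\rho>0$ wherever $\Theta^+=0$, and $\Theta^-_\rho<0$ wherever $\Theta^-=0$.*

*Proof.* By (2.8), (3.2), (5.1) and (5.4), both $\|z\|^2$ and $\|v\|^2$ are less than $\|Q\|^2+\alpha$. By (4.2), $\|\nabla v\|$ is comparable to $\mu^{-1}$. So (3.8) and (5.5) give $E(v)\le\alpha\|\nabla v\|^2$, and Lemma 2.1 gives $d(v)<\eta$.

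By the Gagliardo–Nirenberg inequality and (3.2),
$$\|z\|_4^4\le\|Uz\|_4^4\le C\mu^{-2}\le C\rho\log\rho.$$
Hence $\|\omega^{1/2}Dz\|^2=2K+\frac12\|z\|_4^4\le C\rho\log\rho$. This proves (5.6) and improves (B).

Rescaling (3.4) and (3.8), we get
$$\|\mathcal R\|_{H^{-2}}\lessapprox\mu^2\rho^{1/2}+\rho^{-1/2},\qquad E(\psi)=\mu^2E(v)\le C\rho^{-1/16}\log^C\rho.$$
So Lemma 4.3 applies with $\varepsilon=\rho^{-1/20}$. By (T1) we have $\varepsilon\le b^4$, and (4.13) holds. It yields $(b^{-2})_s\le Cb\le-2C\ell^-_s$. Integrating and using (5.4) and (5.5), we obtain for large $\rho_0$
$$b^{-2}\le2\,b(\psi_0)^{-2}+C\log\rho,\qquad\text{hence}\qquad b\ge c(\log\rho)^{-1/2}. \tag{5.7}$$
This improves (T1).

Finally, $(\log\rho)_s=2\rho\mu^2$. If $\Theta^+=0$, then $\rho\mu^2\ge\delta/2$. Since $b\le C\eta\ll\delta$, (4.13) gives
$$\Theta^+_s\ge-4b+\delta>0.$$
If $\Theta^-=0$, then $\rho\mu^2\le2/\log\rho$. By (4.13) and (5.7),
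$$\Theta^-_s\le-b+8/\log\rho<0.\qquad∎$$

**Lemma 5.2.** *For some $\mu_0$ in (5.2), the solution exists and is trapped on $[\rho_0,\infty)$.*

*Proof.* At $\rho_0$ we have $\mu=\mu_0(1+O(\eta))$. So $\Theta^-(\rho_0)<0$ at the left endpoint of (5.2), and $\Theta^+(\rho_0)>0$ at the right endpoint. Regard $\Theta^\pm(\rho_0)$ as functions of $\mu_0$. Let $\mu_+$ be the smallest zero of $\Theta^+(\rho_0)$, and let $\mu_-$ be the largest zero of $\Theta^-(\rho_0)$ below $\mu_+$. For $\mu_0\in[\mu_-,\mu_+]$ the solution is trapped at $\rho_0$.

Suppose that for each such $\mu_0$ the maximal interval of trapping has a finite endpoint $\rho_*$. By (B) and (2.4), the solution continues past $\rho_*$. By Lemma 5.1, (B) and (T1) are strict at $\rho_*$. So exactly one of $\Theta^+$, $\Theta^-$ vanishes there. This divides $[\mu_-,\mu_+]$ into two disjoint sets $J_+$ and $J_-$.

By Lemma 5.1 the crossing at $\rho_*$ is transversal, and neither function vanishes before $\rho_*$. By continuous dependence on the data, $J_+$ and $J_-$ are relatively open. Also $\mu_\pm\in J_\pm$. This contradicts the connectedness of the interval. ∎

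### 5.2 Return to Cartesian coordinates

We can now state our main result, in the original normalization of $f$.

**Theorem 5.3.** *Assume (A1)–(A2) and let $\kappa=(8/f'''(0))^{1/2}$. For every $\delta_0>0$ there are radial data in $C_c^\infty(\mathbb R^2)\times C_c^\infty(\mathbb R^2)$ for which the solution $u$ of (1.1) has the following properties.*

1. *It is smooth on $[0,\infty)\times\mathbb R^2$ and bounded in $H^1\times L^2$. Its energy satisfies $|\mathcal E(u)-\frac12\kappa^2\|Q\|^2|\le\delta_0$.*
2. *For large $t$, $\|u(t)\|_\infty\le Ct^{-1/2}\log t$.*
3. *For large $t$ there are $\theta(t)\in\mathbb R$ and $\lambda(t)\in\big[\frac12\sqrt{t/\log t},\sqrt t\,\big]$ such that*
$$\Big\|(u,u_t)(t)-\frac\kappa{\lambda(t)}Q\Big(\frac\cdot{\lambda(t)}\Big)\big(\cos\theta(t),-\sin\theta(t)\big)\Big\|_{H^1\times L^2}\le\delta_0. \tag{5.8}$$

*Proof.* We normalize $\kappa=1$ and take $\delta\ll\delta_0^2$. Let $w$ be given by Lemma 5.2 and let $u=w/\rho$.

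The data (5.3) are supported in $r\le C\mu_0\le1$. By finite speed of propagation, $u$ is supported in $t-|x|\ge\rho_0/e$. For $t\ge2\rho_0$ this set lies strictly above the hyperboloid $\rho=\rho_0$, because $2>\cosh1$. Extending $u$ by $0$, we obtain a smooth solution of (1.1) for $t\ge2\rho_0$, with compact support in $x$. At the end we translate time by $2\rho_0$.

*Proof of (2).* For $r\le1$, $\rho$ is comparable to $t$, and (2.4) and (5.6) give $|u|\le C\rho^{-1/2}\log\rho$. For $r\ge1$, $\rho\sinh r$ is comparable to $t$, and they give
$$|u|^2\le\frac{C\rho^{-1/2}\log\rho}{\rho\sinh r}\le\frac Ct.$$

*Proof of (1).* By (2) and conservation of energy, $(u,u_t)$ is bounded in $H^1\times L^2$, and
$$\|(u,u_t)(t)\|_{H^1\times L^2}^2\to2\mathcal E(u). \tag{5.9}$$
We parametrize each hyperboloid by $x$. Then $dx=\rho^2\cosh r\,d\mathrm{vol}_{\mathbb H}$, and
$$\partial_t=\cosh r\,\partial_\rho-\rho^{-1}\sinh r\,\partial_r,\qquad\partial_{|x|}=-\sinh r\,\partial_\rho+\rho^{-1}\cosh r\,\partial_r.$$
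Also $w+iw_\rho=z+\mathcal O(\rho^{-1/2})$ and $\rho^{-1}\nabla w=\mathcal O(\rho^{-1/2})$. So on any part of a hyperboloid of the form $r\le C\rho^{-1/2}$ we have, as $\rho\to\infty$,
$$u+iu_t=\rho^{-1}z+o(1),\qquad\nabla_xu=o(1)\qquad\text{in }L^2(dx). \tag{5.10}$$
The energy $\mathcal E(u)$ equals the energy flux through the hyperboloid $\rho=\rho_0$. By (5.3) and (5.10), this flux tends to $\frac12\|\psi_0\|^2$ as $\rho_0\to\infty$. Hence
$$|2\mathcal E(u)-\|Q\|^2|\le C\delta. \tag{5.11}$$

*Proof of (3).* Given a large $t$, define $\rho$ by $t^2=\rho^2+\rho$. Let $\mu$ and $\gamma$ be the parameters at this value of $\rho$, and set $\lambda=\rho\mu$. By (5.5),
$$\frac\rho{2\log\rho}\le\lambda^2\le2\delta\rho.$$
This gives the stated range of $\lambda$, also after the translation in time. Keeping $\lambda$ and $\gamma$ frozen, set
$$u_*(t',x)=\lambda^{-1}Q(x/\lambda)\cos(t'-\gamma).$$
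We compare $u$ and $u_*$ in the region
$$\Omega=\big\{(t',x):\ \sqrt{\rho^2+|x|^2}\le t'\le t\big\}.$$
Its height is at most $\frac12$. Its top is the disc $|x|\le\sqrt\rho$, and its bottom has slope at most $\rho^{-1/2}$.

On the bottom, (5.10), (3.2), (3.3) and (4.2) give
$$u+iu_t=e^{i(\gamma-\rho)}\lambda^{-1}Q(x/\lambda)+O(\eta)\qquad\text{in }L^2(dx).$$
There we also have $u_*+i\partial_tu_*=e^{i(\gamma-t')}\lambda^{-1}Q(x/\lambda)$, with
$$0\le t'-\rho\le\frac{|x|^2}{2\rho}\le\delta\,\frac{|x|^2}{\lambda^2}.$$
The spatial gradients of $u$ and $u_*$ are $o(1)$ in $L^2$. So $u-u_*$ has energy norm $O(\delta)$ on the bottom.

In $\Omega$ we have
$$(\partial_t^2-\Delta+1)(u-u_*)=f(u)+\Delta u_*.$$
Here $\|\Delta u_*\|\le C\lambda^{-2}$, and $\|f(u)\|\le C\|u\|_\infty^2\|u\|\to0$. By the energy inequality, $u-u_*$ has energy norm $O(\delta)$ on the top disc.

The squared energy norm of $u_*$ is $\|Q\|^2+o(1)$. The part of it outside the disc is $O(\lambda^2/\rho)+o(1)=O(\delta)$. Therefore the squared energy norm of $u(t)$ on the disc is at least $\|Q\|^2-C\delta$. By (5.9) and (5.11), it is $O(\delta)$ outside the disc. So the left hand side of (5.8), with $\theta=t-\gamma$, is $O(\delta^{1/2})$. ∎

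**Corollary 5.4.** *Let $u$ be as in Theorem 5.3, with $\delta_0<\kappa\|Q\|$. Let $u_L$ be any finite energy solution of the free Klein–Gordon equation, let $\mathcal K\subset H^1\times L^2$ be any compact set, and let $n\ge0$. Then*
$$\liminf_{t\to\infty}\ \inf_{W_j\in\mathcal K,\ x_j\in\mathbb R^2}\Big\|(u,u_t)(t)-(u_L,\partial_tu_L)(t)-\sum_{j=1}^nW_j(\cdot-x_j)\Big\|_{H^1\times L^2}\ge\kappa\|Q\|-\delta_0>0.$$

*Proof.* Let $\chi_\nu$ be the Fourier projection on $|\xi|\le\nu$. It commutes with the translations and with the free flow, and these are isometries of $H^1\times L^2$. As $\nu\to0$, it tends to $0$ uniformly on compact sets. So, applied to the free wave and to the sum, it gives a term which tends to $0$ with $\nu$, uniformly in $t$, $W_j$ and $x_j$.

On the other hand, $\lambda(t)\to\infty$. So for every $\nu>0$, (5.8) gives $\liminf_{t\to\infty}\|\chi_\nu(u,u_t)(t)\|_{H^1\times L^2}\ge\kappa\|Q\|-\delta_0$. ∎

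**Remark 5.5.** The conclusion is not tied to the particular path of data (5.3). Lemma 5.2 uses only continuity in $\mu_0$ and strict inequalities at $\rho_0$. So every continuous path of smooth radial data supported in $r\le1$, and close enough to (5.3) in $H^2(\mathbb H^2)$, contains a solution which is trapped forever.

**Remark 5.6.** The log-log law of [MR2, MR3] suggests that $\lambda(t)^2$ is of order $t/\log\log t$, and that the remainder in (5.8) scatters. We prove neither statement.

## 6. The sine-Gordon and the cubic Klein–Gordon equations

**The sine-Gordon equation.** For
$$u_{tt}-\Delta u+\sin u=0$$
we have $f'''(0)=1$ and $\kappa^2=8$. By Derrick's scaling argument there are no nonconstant static solutions of finite energy. So the soliton resolution conjecture predicts scattering for all solutions which are bounded in $H^1\times L^2$. By Theorem 5.3 and Corollary 5.4, scattering fails for some smooth compactly supported data with energy arbitrarily close to $4\|Q\|^2$.

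**The cubic Klein–Gordon equation.** For
$$u_{tt}-\Delta u+u=u^3$$
we have $\kappa^2=\frac43$. Here $Q$ is also a static solution, with $\mathcal E(Q)=\frac12\|Q\|^2$. Below this energy, global solutions scatter [KSV]. Our solutions have energy arbitrarily close to $\frac43\mathcal E(Q)$. Thus soliton resolution fails already below the energy of two ground states.
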